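\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\title{Arbitrary dynamics in competition systems\\ via the shape of the domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}

\begin{document}
\maketitle

\renewcommand{\thefootnote}{}
\footnotetext{\textbf{Mathematics Subject Classification (2020):} 35K57, 35B40, 37C65, 37L10, 92D25}
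\footnotetext{\textbf{Keywords:} Lotka-Volterra competition system, monotone dynamical system, realisation of vector fields, periodic solutions, chaos, Lyapunov function}

\begin{abstract}
  We consider Lotka-Volterra competition systems with diffusion, constant coefficients and Neumann boundary conditions. Suppose that two species compete strongly and differ in the ratio of growth rate to diffusion rate. We prove that every finite dimensional vector field then occurs, up to an arbitrarily small $C^1$-error, on a manifold of positive solutions. The equations are fixed and only the domain is chosen, in any dimension $N\geq 2$. In particular, the classical two-species model has periodic and chaotic solutions. If instead the two species have the same growth rate and the same diffusion rate, then on every domain every solution converges to an equilibrium. For an open set of three-species systems the prescribed dynamics can be made attracting.
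\end{abstract}

\section{Introduction}
Two competing species generate an order preserving semiflow, and most of what is known about their long time behaviour rests on that fact, see \cite{hess-lazer,hirsch}. A recent treatment under very weak hypotheses is due to Arendt and Daners \cite{arendt-daners}. They show that the solutions starting at an ordered pair of sub- and super-solutions tend to the smallest and the largest equilibrium enclosed by the pair, and they apply this to the Lotka-Volterra system. The fate of the orbits between these two equilibria is left undecided. As noted in \cite[Remark~5.5]{arendt-daners}, monotonicity alone does not exclude periodic orbits. One may still hope that the classical model, with its quadratic non-linearity and constant coefficients, is too rigid to do anything but converge. We show that it is in fact as complicated as an arbitrary ordinary differential equation, unless its coefficients satisfy one algebraic relation.

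By a \emph{domain} we mean a bounded connected open set $\Omega\subseteq\R^N$ with $C^\infty$-boundary. The dimension $N\geq 2$ is arbitrary and fixed. We consider the system
\begin{equation}
  \label{eq:rd}
  \begin{aligned}
    \partial_tU&=D\Delta U+F(U)&&\text{in }\Omega,\\
    \partial_\nu U&=0&&\text{on }\partial\Omega
  \end{aligned}
\end{equation}
in the space $E:=C(\bar\Omega,\R^m)$. Here $D=\diag(d_1,\dots,d_m)$ with $d_k>0$, and $F_k(U)=U_kf_k(U)$ with $f_k\in C^\infty(\R^m)$. The \emph{Lotka-Volterra competition system} is the case
\begin{equation}
  \label{eq:lv}
  f_k(U)=a_k-\sum_{j=1}^mb_{kj}U_j
\end{equation}
with positive constants $a_k$ and $b_{kj}$. If $m=2$, then the competition is called \emph{strong} if
\begin{equation}
  \label{eq:strong}
  \frac{b_{11}}{b_{21}}<\frac{a_1}{a_2}<\frac{b_{12}}{b_{22}}.
\end{equation}

If one of these inequalities is reversed, then all positive solutions tend to a constant equilibrium whatever the domain, see \cite{brown}, and \cite{he-ni} for heterogeneous habitats. Under \eqref{eq:strong} the domain matters. Stable non-constant equilibria exist on dumbbells \cite{matano-mimura}, but not on convex domains \cite{kishimoto-weinberger}. The generic solution approaches the set of equilibria \cite{hirsch}. Convergence results for all solutions have been obtained on a fixed domain for very large interspecific coefficients, under non-degeneracy assumptions, see \cite{dancer-zhang}. We are not aware of an earlier example of a non-convergent solution of \eqref{eq:rd}, \eqref{eq:lv} with $m=2$.

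\begin{definition}[Universal system]
  \label{def:universal}
  Let $O\subseteq\R^n$ be open and $X\in C^1(O,\R^n)$. We say that \eqref{eq:rd} \emph{contains} $X$ on the domain $\Omega$ if there are $c>0$ and a $C^1$-embedding $\Psi\colon O\to E$ such that all components of every $\Psi(x)$ are strictly positive, and $t\mapsto\Psi(x(ct))$ solves \eqref{eq:rd} whenever $\dot x=X(x)$. It contains $X$ \emph{stably} if in addition $\Psi$ maps every asymptotically stable compact invariant set of $X$ to a set which is asymptotically stable for \eqref{eq:rd} in $E$.

  We call \eqref{eq:rd} \emph{(stably) universal} if for every $n\geq 1$, every $X\in C^1(\R^n,\R^n)$, every ball $O\subseteq\R^n$ and every $\varepsilon>0$ there is a domain on which \eqref{eq:rd} (stably) contains a vector field $\tilde X$ with $\|\tilde X-X\|_{C^1(O)}<\varepsilon$.
\end{definition}

Note that $D$ and $F$ may not depend on $X$. Our main result reads as follows.

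\begin{theorem}
  \label{thm:main}
  For the Lotka-Volterra competition system \eqref{eq:rd}, \eqref{eq:lv} the following is true.
  \begin{enumerate}[\normalfont (i)]
  \item Let $m=2$ and assume \eqref{eq:strong}. If $a_1/d_1\neq a_2/d_2$, then the system is universal.
  \item Let $m=2$ and assume \eqref{eq:strong}. If $a_1=a_2$ and $d_1=d_2$, then on every domain every non-negative solution converges in $E$ to an equilibrium as $t\to\infty$.
  \item Let $m=3$. The system is stably universal for all coefficients in a neighbourhood of
    \begin{equation}
      \label{eq:three}
      d_k=a_k=1,\qquad
      (b_{kj})=\begin{bmatrix}1&5&2\\2&1&5\\5&2&1\end{bmatrix}.
    \end{equation}
  \end{enumerate}
\end{theorem}

For strong competitors with equal diffusion rates, (i) and (ii) form a complete dichotomy: all solutions converge on all domains if $a_1=a_2$, and the system is universal otherwise.

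Compact hyperbolic sets and hyperbolic attractors persist, up to orbit equivalence, under $C^1$-small changes of a vector field, see \cite[Section~18.2]{katok-hasselblatt}. Choosing $X$ with a hyperbolic periodic orbit, a suspended horseshoe or a hyperbolic attractor we therefore obtain the following consequence.

\begin{corollary}
  For every choice of coefficients as in Theorem~\ref{thm:main}(i) there is a domain on which the system has non-stationary positive time-periodic solutions and a compact invariant set of positive topological entropy. For coefficients as in Theorem~\ref{thm:main}(iii), every hyperbolic attractor of a flow in any $\R^n$ is orbit equivalent to an asymptotically stable invariant set of the system on some domain.
\end{corollary}

Some comments on the scope of the theorem and on related work are in order.

\begin{remark}
  (a) A monotone semiflow has no attracting periodic orbits \cite{hirsch}. Hence two competitors are never stably universal, and three is the least number of species for which a statement like (iii) can hold.

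  (b) We do not decide the case $a_1/d_1=a_2/d_2$ with $d_1\neq d_2$. Our domains have narrow necks, so we also say nothing about periodic solutions on convex domains.

  (c) Smale \cite{smale} found arbitrary dynamics in competitive ordinary differential equations, choosing both the number of species and the non-linearity. The realisation of vector fields on centre manifolds of parabolic equations was developed by Pol\'a\v cik and others, see the survey \cite{polacik}. The results closest to ours are those of Dancer and Pol\'a\v cik \cite{dancer-polacik}, who choose the domain together with a non-linearity $f(u,\nabla u)$, and of Vakulenko \cite{vakulenko00,vakulenko18}, who obtains arbitrary structurally stable attractors for reaction-diffusion systems by choosing space dependent terms. In Theorem~\ref{thm:main} nothing in the equations is at our disposal.

  (d) Parts (i) and (iii) follow from a criterion for general $F$, Theorem~\ref{thm:criterion}. The domain consists of chambers, some of which are kept close to a saddle-node by larger neighbours. Diffusion couples these chambers symmetrically. However, a signal sent through a chain of chambers in different states can be amplified differently in the two directions. This asymmetry is enough to build any vector field.
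\end{remark}

\section{Realisable vector fields and slow variables}
\label{sec:realisable}
The proof of universality passes through several singular limits. To keep them apart we collect the vector fields obtained so far in a class, and show that this class is closed under the elimination of fast variables. In Sections~\ref{sec:realisable}--\ref{sec:criterion} we fix $D$ and $F$, and do not assume \eqref{eq:lv}. We write $O'\Subset O$ if $O'$ is open and relatively compact in $O$. A matrix is \emph{hyperbolic} if it has no eigenvalue on $i\R$, and \emph{stable} if all its eigenvalues have negative real part.

\begin{definition}[Realisable vector field]
  A $C^1$ vector field $X$ on an open set $O\subseteq\R^n$ belongs to $\cR$ if for every $O'\Subset O$ it is a limit in $C^1(O')$ of vector fields, each of which is contained in \eqref{eq:rd} on some domain. It belongs to $\cR_s$ if these vector fields can be chosen to be stably contained.
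\end{definition}

Clearly $\cR_s\subseteq\cR$. Both classes are closed under restriction, invertible affine changes of variables, multiplication by positive constants and limits in $C^1_{\mathrm{loc}}$.

\begin{lemma}[Elimination of fast variables]
  \label{lem:slow}
  Let $B$ be a hyperbolic $k\times k$ matrix and let $X_0\in C^1(\R^n\times\R^k,\R^n)$. Suppose that for every ball $O\subseteq\R^n$ there is $\rho>0$ such that, for all small $\eta>0$, the class $\cR$ contains a vector field
  \begin{equation}
    \label{eq:slow}
    \dot x=X_\eta(x,y),\qquad \dot y=\eta^{-1}By+R_\eta(x,y)
  \end{equation}
  on $O\times\{|y|<\rho\}$, and that $X_\eta\to X_0$ and $\eta R_\eta\to 0$ in $C^1$ on that set as $\eta\to0$. Then $X_0(\cdot\,,0)\in\cR$. If $B$ is stable, then the same holds for $\cR_s$ in place of $\cR$.
\end{lemma}
\begin{proof}
  Take balls $O''\Subset O'\Subset O$. On some domain, \eqref{eq:rd} contains a vector field whose $C^1$-distance from \eqref{eq:slow} on $O'\times\{|y|<\rho/2\}$ is less than $\eta$. It has the form \eqref{eq:slow} with maps $\tilde X_\eta$, $\tilde R_\eta$ that have the same limiting behaviour. Let $\Psi_\eta$ be the corresponding embedding. After multiplication by $\eta$ this vector field differs from $(0,By)$ by $o(1)$ in $C^1$. By Lemma~\ref{lem:centre} in the appendix it has a locally invariant graph $y=\Theta_\eta(x)$ over $O''$ with $\Theta_\eta\to0$ in $C^1$. The embedding $x\mapsto\Psi_\eta(x,\Theta_\eta(x))$ shows that \eqref{eq:rd} contains $\tilde X_\eta(x,\Theta_\eta(x))$, which tends to $X_0(x,0)$ in $C^1(O'')$. In the stable case both $x\mapsto(x,\Theta_\eta(x))$ and $\Psi_\eta$ preserve asymptotic stability, and so does their composition.
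\end{proof}

We often apply the lemma to fast equations of the form $\dot y=\eta^{-1}(By+g(x))+O(1)$. It is then understood that $y+B^{-1}g(x)$ is taken as the new fast variable. The limit field is obtained by substituting $y=-B^{-1}g(x)$.

\section{Domains with narrow necks and patch systems}
\label{sec:patch}
The purpose of this section is to supply the first members of $\cR_s$. A symmetric matrix $(c_{ij})$ with $c_{ij}\geq0$ and $c_{ii}=0$ is called \emph{planar} if the graph with edges $\{i,j\}$, $c_{ij}>0$, is planar. Given \emph{masses} $M_i>0$, the \emph{patch system} with \emph{conductances} $c_{ij}$ is
\begin{equation}
  \label{eq:patch}
  \dot z_i=F(z_i)+\frac1{M_i}\sum_{j=1}^kc_{ij}D(z_j-z_i),\qquad z_i\in(0,\infty)^m,\quad i=1,\dots,k.
\end{equation}
The reduction of \eqref{eq:rd} to such systems on domains with thin channels goes back to Hale and Vegas \cite{hale-vegas}, Morita \cite{morita}, and Morita and Jimbo \cite{morita-jimbo}. We prove the version we need. Conical necks are used instead of channels because they give uniform estimates in the supremum norm directly.

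\begin{proposition}[Patch systems]
  \label{prop:patch}
  If $(c_{ij})$ is planar, then \eqref{eq:patch} belongs to $\cR_s$.
\end{proposition}
\begin{proof}
  We may assume that the graph is connected, since we can add edges and let their conductances tend to zero.

  (I) We construct the domains. Draw the graph in $\R^2\subseteq\R^N$ with straight edges and without crossings. Near the midpoint $x_e$ of an edge $e=\{i,j\}$ use orthogonal coordinates $(x',x_N)$ with origin $x_e$ and with the $x_N$-axis along $e$. Choose bounded connected open sets $Q_1,\dots,Q_k$ and $\rho,\vartheta>0$ with the following properties. Apart from the points $x_e$, the closures of the $Q_i$ are disjoint and their boundaries are smooth. The balls $B(x_e,2\rho)$ are disjoint, and in each of them $\bigcup_l Q_l$ is the double cone $|x'|<|x_N|$, with one half in $Q_i$ and the other in $Q_j$. Finally $|Q_i|=\vartheta M_i$. For small $\vartheta$ we obtain $Q_i$ by attaching thin pointed rods along the half-edges to a ball of suitable radius about the vertex $i$, and rounding off.

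  Fix a smooth, even, convex function $\phi>0$ with $\phi(s)=|s|$ for $|s|\geq1$. Replacing each double cone by
  \begin{equation*}
    |x'|<\varepsilon_e\phi(x_N/\varepsilon_e)
  \end{equation*}
  with small $\varepsilon_e>0$ we obtain a domain. Its part in $B(x_e,\rho)$ ends in two spherical caps. Let $h_e$ minimise the Dirichlet integral over this part among the functions equal to $0$ on one cap and to $1$ on the other, and let $\gamma_e$ be the minimum. Then $0\leq h_e\leq1$, and $\gamma_e$ is positive and continuous in $\varepsilon_e$. As points have capacity zero for $N\geq2$, we have $\gamma_e\to0$ as $\varepsilon_e\to0$. For all small $\delta>0$ we can thus choose the $\varepsilon_e$ such that $\gamma_e=\delta\vartheta c_{ij}$, and $\varepsilon_e\to0$ as $\delta\to0$. Denote the resulting domain by $\Omega_\delta$. All constants below are independent of $\delta$.

  The domains $\Omega_\delta$ satisfy an interior cone condition with a fixed cone. Indeed, let $x\in\Omega_\delta\cap B(x_e,\rho)$ with, say, $x_N\geq0$. Suppose that $|y|<\rho$, $|y'|<y_N$ and $-2x'\cdot y'\geq|x'||y'|$. Then $|x'+y'|\leq\max\{|x'|,|y'|\}$ and hence $x+y\in\Omega_\delta$. It follows that
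  \begin{equation}
    \label{eq:sobolev}
    \|\psi\|_q\leq C\|\psi\|_{H^1}\qquad\text{and}\qquad\|e^{\Delta}\psi\|_\infty\leq C\|\psi\|_2
  \end{equation}
  for some $q>2$, where $\Delta$ is the Neumann Laplacian on $\Omega_\delta$. The first inequality is \cite[Theorem~4.12]{adams}, and it implies the second, see \cite[Section~2.4]{davies}.

  (II) We determine the small eigenvalues. Write $\mathfrak a(\psi,\chi):=\int_{\Omega_\delta}\nabla\psi\cdot\nabla\chi$. Let $\chi_i\in H^1(\Omega_\delta)$ be equal to $h_e$ or $1-h_e$ in the balls $B(x_e,\rho)$ adjacent to $Q_i$, and equal to $1_{Q_i}$ elsewhere. The $\chi_i$ form a partition of unity, $\|\chi_i-1_{Q_i}\|_2\to0$, and
  \begin{equation}
    \label{eq:form}
    \mathfrak a\Bigl(\chi_i,\sum_j\xi_j\chi_j\Bigr)=\delta\vartheta\sum_jc_{ij}(\xi_i-\xi_j)
  \end{equation}
  for $\xi\in\R^k$. So the first $k$ eigenvalues of $-\Delta$ are $O(\delta)$. If $\psi$ has mean zero on every $Q_i$, then Poincar\'e's inequality on the $Q_i$ and \eqref{eq:sobolev} give
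  \begin{equation*}
    \|\psi\|_2^2\leq C\|\nabla\psi\|_2^2+C\Bigl|\Omega_\delta\setminus\bigcup Q_i\Bigr|^{1-2/q}\|\psi\|_{H^1}^2.
  \end{equation*}
  Hence all other eigenvalues are bounded away from zero. Let $P$ be the orthogonal projection onto the span of the first $k$ eigenfunctions. From \eqref{eq:sobolev} and the contractivity of $e^{t\Delta}$ in $L^\infty$ we get
  \begin{equation}
    \label{eq:decay}
    \|P\psi\|_\infty\leq C\|\psi\|_2\qquad\text{and}\qquad
    \|e^{t\Delta}(I-P)\psi\|_\infty\leq Ce^{-t/C}\|\psi\|_\infty
  \end{equation}
  for all $t\geq0$.

  Put $\varphi_i:=P\chi_i$ and $\psi_i:=\chi_i-\varphi_i$. We claim that $\|\psi_i\|_{H^1}=o(\sqrt\delta)$. Testing the equation for $h_e$ with $\min\{h_e,s\}-sh_e$ shows that
  \begin{equation*}
    \int_{\{h_e<s\}}|\nabla h_e|^2=s\gamma_e
  \end{equation*}
  for $0<s<1$, and likewise for $1-h_e$. On the two components of the fixed set $A_e:=\{x\in\Omega_\delta\colon\rho/2<|x-x_e|<\rho\}$ the function $h_e$ tends uniformly to $0$ and to $1$. This follows from $\gamma_e\to0$ and the local $L^2$-$L^\infty$ estimate for elliptic equations. Therefore $\int_{A_e}|\nabla h_e|^2=o(\delta)$. Let $\zeta$ be a fixed cut-off function supported in the balls $B(x_e,\rho)$ and equal to one on the balls $B(x_e,\rho/2)$. Then $\mathfrak a(\chi_i,\zeta\psi_i)=0$, and so
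  \begin{equation*}
    C^{-1}\|\psi_i\|_{H^1}^2\leq\mathfrak a(\psi_i,\psi_i)=\mathfrak a(\chi_i,\psi_i)=\mathfrak a\bigl(\chi_i,(1-\zeta)\psi_i\bigr)\leq o(\sqrt\delta)\|\psi_i\|_{H^1}.
  \end{equation*}
  This proves the claim. As a consequence,
  \begin{equation}
    \label{eq:phi}
    \mathfrak a(\varphi_i,\varphi_j)=\mathfrak a(\chi_i,\chi_j)+o(\delta),\qquad
    \|\varphi_i-1_{Q_i}\|_2\to0,\qquad
    \|\varphi_i-e^\Delta\chi_i\|_\infty\to0.
  \end{equation}
  For the last assertion write $\varphi_i-e^\Delta\chi_i=(I-e^\Delta)\varphi_i-e^\Delta\psi_i$ and use \eqref{eq:sobolev} and \eqref{eq:decay}.

  (III) We reduce the equation. On the domain $\sqrt\delta\,\Omega_\delta$ the system \eqref{eq:rd} is equivalent to $\partial_tU=\delta^{-1}D\Delta U+F(U)$ on $\Omega_\delta$. Write $U=\sum_iz_i\varphi_i+y$ with $z_i\in\R^m$ and $Py=0$. Then $\dot y=\delta^{-1}D\Delta y+(I-P)F(U)$ and $\dot z=X_\delta(z,y)$, where $X_\delta$ is determined by
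  \begin{equation*}
    \sum_j\dot z_j\int_{\Omega_\delta}\varphi_i\varphi_j=-\delta^{-1}\sum_j\mathfrak a(\varphi_i,\varphi_j)Dz_j+\int_{\Omega_\delta}F(U)\varphi_i.
  \end{equation*}
  Equip the space of the $y$ with the supremum norm. By \eqref{eq:form}--\eqref{eq:phi} the maps $X_\delta$ and $(I-P)F(U)$ are bounded in $C^2$ on bounded sets, and $X_\delta(\cdot\,,0)$ tends to the vector field \eqref{eq:patch} in $C^1_{\mathrm{loc}}$. Let $O'$ be relatively compact in the set of positive states. After multiplying the equations by $\delta$ we can apply Lemma~\ref{lem:centre}, by \eqref{eq:decay} in its stable form. It provides graphs $y=\Theta_\delta(z)$ with $\Theta_\delta\to0$ in $C^1(O')$, and the vector fields $X_\delta(z,\Theta_\delta(z))$ tend to \eqref{eq:patch} in $C^1(O')$. Finally, the functions $e^\Delta\chi_i$ form a non-negative partition of unity. Hence by \eqref{eq:phi} all components of $\sum_iz_i\varphi_i+\Theta_\delta(z)$ are strictly positive for $z\in O'$ and small $\delta$.
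\end{proof}

\section{Networks of folds}
\label{sec:folds}
A patch of very large mass stays near a zero of $F$ and acts on a small neighbour as a constant supply. We use such supplies to hold small patches near a saddle-node.

\begin{definition}[Source and fold]
  \label{def:fold}
  A \emph{source} is a point $Z\in[0,\infty)^m$ such that $F(Z)=0$, the matrix $F'(Z)$ is hyperbolic, and $f_k(Z)<0$ whenever the $k$-th component of $Z$ vanishes. A \emph{fold} consists of a point $W\in(0,\infty)^m$, finitely many sources $Z^\nu$ and weights $\kappa^\nu>0$ with sum $\kappa$ such that
  \begin{enumerate}[(a)]
  \item $F(W)+\sum_\nu\kappa^\nu D(Z^\nu-W)=0$;
  \item the only eigenvalue of $J:=F'(W)-\kappa D$ on $i\R$ is $0$, and it is algebraically simple;
  \item if $Jr=0$, $J^Tl=0$ and $l\cdot r=1$, then $q:=\frac12\,l\cdot F''(W)[r,r]\neq0$, and $l\cdot D(Z^\nu-W)\neq0$ for some $\nu$.
  \end{enumerate}
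  The fold is \emph{stable} if all $F'(Z^\nu)$ and the restriction of $J$ to $l^\perp$ are stable.
\end{definition}

For each fold we fix such vectors $r$ and $l$. Given folds labelled $i$ and $j$ we set
\begin{equation*}
  K(i,j):=l_i\cdot Dr_j.
\end{equation*}
The normal form in the next proposition is familiar from weakly connected neural networks \cite{hoppensteadt}. What matters here is that its coefficients can be set by masses and conductances alone.

\begin{proposition}[Coupled folds]
  \label{prop:folds}
  Assign a fold to each $i\in\{1,\dots,n\}$, with repetitions allowed. Let $(c_{ij})$ be planar and let $\beta,\mu\in\R^n$. Then the vector field
  \begin{equation}
    \label{eq:folds}
    \dot x_i=q_ix_i^2+\beta_ix_i+\mu_i+\sum_jc_{ij}K(i,j)x_j
  \end{equation}
  on $\R^n$ belongs to $\cR$. If the folds are stable, then it belongs to $\cR_s$.
\end{proposition}
\begin{proof}
  Number the sources such that $e_i:=D(Z_i^1-W_i)$ satisfies $l_i\cdot e_i\neq0$. As the range of $J_i$ is $l_i^\perp$, there exist $\bar\xi_i\in\R^m$ and $s_i\in\R$ with
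  \begin{equation}
    \label{eq:first-order}
    J_i\bar\xi_i+s_ie_i+\sum_jc_{ij}D(W_j-W_i)=0.
  \end{equation}
  Let $\theta\in\R^n$. Put $\kappa_i^1(\eta):=\kappa_i^1+\eta s_i+\eta^2\theta_i$ and $\kappa_i^\nu(\eta):=\kappa_i^\nu$ for $\nu\neq1$. Take patches $U_i$ of mass one, joined by conductances $\eta c_{ij}$. For each $\nu$ attach to $U_i$ a further patch $V_i^\nu$ of mass $\eta^{-2}$ with conductance $\kappa_i^\nu(\eta)$. The graph remains planar. By Proposition~\ref{prop:patch} the class $\cR_s$ contains, for small $\eta>0$, the system
  \begin{align*}
    \dot U_i&=F(U_i)+\sum_\nu\kappa_i^\nu(\eta)D(V_i^\nu-U_i)+\eta\sum_jc_{ij}D(U_j-U_i),\\
    \dot V_i^\nu&=F(V_i^\nu)+\eta^2\kappa_i^\nu(\eta)D(U_i-V_i^\nu)
  \end{align*}
  on the set of positive states. We substitute
  \begin{equation*}
    U_i=W_i+\eta\xi_i,\qquad \xi_i=\bar\xi_i+x_ir_i+y_i,\qquad
    V_i^\nu=Z_i^\nu+\eta^2(\bar\zeta_i^\nu+\zeta_i^\nu),
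  \end{equation*}
  where $y_i\in l_i^\perp$ and $\bar\zeta_i^\nu:=\kappa_i^\nu F'(Z_i^\nu)^{-1}D(Z_i^\nu-W_i)$. If the $k$-th component of $Z_i^\nu$ vanishes, then that of $\bar\zeta_i^\nu$ equals $-\kappa_i^\nu d_k(W_i)_k/f_k(Z_i^\nu)>0$. Hence there is $\rho>0$ such that the states are positive if $x$ lies in a given ball, $|(y,\zeta)|<\rho$ and $\eta$ is small.

  We use $\eta t$ as the new time. By Taylor's formula, Definition~\ref{def:fold}(a) and \eqref{eq:first-order} the system becomes
  \begin{equation*}
    \dot\xi_i=\eta^{-1}J_iy_i+N_i+O(\eta),\qquad
    \dot\zeta_i^\nu=\eta^{-1}F'(Z_i^\nu)\zeta_i^\nu+O(1).
  \end{equation*}
  The error terms are measured in $C^1$ on bounded sets, and
  \begin{equation*}
    N_i=\tfrac12F''(W_i)[\xi_i,\xi_i]+\theta_ie_i-s_iD\xi_i+\sum_\nu\kappa_i^\nu D(\bar\zeta_i^\nu+\zeta_i^\nu)+\sum_jc_{ij}D(\xi_j-\xi_i).
  \end{equation*}
  In particular $\dot x_i=l_i\cdot N_i+O(\eta)$. Lemma~\ref{lem:slow} applies with fast variable $(y,\zeta)$. Evaluating $l_i\cdot N_i$ at $y=0$, $\zeta=0$ gives \eqref{eq:folds} with some $\beta$ that is independent of $\theta$. Since $l_i\cdot e_i\neq0$, every $\mu$ is attained by a suitable $\theta$. Finally, a translation of $x$ by $x^0$ adds $2q_ix_i^0$ to $\beta_i$ and otherwise changes only $\mu$. As $q_i\neq0$, every $\beta$ is attained as well.
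\end{proof}

\section{A criterion for universality}
\label{sec:criterion}
We now remove the restrictions on the coupling in \eqref{eq:folds}. Fix a fold, labelled $0$. A \emph{loop} is a finite sequence of folds $\tau_1,\dots,\tau_p$ with $p\geq1$. Its forward and backward \emph{gains} are
\begin{align*}
  \omega^+&:=K(0,\tau_1)K(\tau_1,\tau_2)\cdots K(\tau_p,0),\\
  \omega^-&:=K(0,\tau_p)K(\tau_p,\tau_{p-1})\cdots K(\tau_1,0).
\end{align*}
In analogy with Kolmogorov's criterion for Markov chains we call the loop \emph{irreversible} if $|\omega^+|\neq|\omega^-|$. We call it \emph{stable} if $0,\tau_1,\dots,\tau_p$ are stable folds.

\begin{theorem}[Criterion for universality]
  \label{thm:criterion}
  If there is an irreversible loop, then \eqref{eq:rd} is universal. If there are a stable irreversible loop and a stable loop with $\omega^+<0$, then \eqref{eq:rd} is stably universal.
\end{theorem}

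Both statements are proved together. In the rest of the section $\cR_*$ stands for $\cR$ under the first hypothesis and for $\cR_s$ under the second. We consider vector fields
\begin{equation}
  \label{eq:network}
  \dot x_i=\lambda_ix_i^2+\mu_i+\sum_jA_{ij}x_j
\end{equation}
with arbitrary real coefficients. The \emph{diagram} of \eqref{eq:network} is the directed graph with an arrow $j\to i$ whenever $i\neq j$ and $A_{ij}\neq0$.

\begin{lemma}[Arbitrary coupling]
  \label{lem:coupling}
  If its diagram is planar, then \eqref{eq:network} belongs to $\cR_*$.
\end{lemma}
\begin{proof}
  Reversing a loop interchanges its two gains. Hence the pairs $(\omega^+,\omega^-)$ of an irreversible loop and of its reverse span $\R^2$.

  Under the second hypothesis, every point of $\R^2$ is even a non-negative combination of the pairs belonging to stable loops. To see this note that joining two loops, with the fold $0$ in between, multiplies the gains. Take a stable loop with $|\omega^+|>|\omega^-|$ and repeat it $2j$ times. The direction of the resulting pair tends to $(1,0)$ as $j\to\infty$. Appending the loop with negative forward gain gives the limit direction $(-1,0)$, and reversal gives $(0,\pm1)$. So the convex cone generated by these pairs is dense in $\R^2$, and thus equals $\R^2$.

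  By scaling the $x_i$ and passing to a limit it suffices to treat $\lambda_i=q_0$ for all $i$. Assign the fold $0$ to every vertex. For each pair $\{i,j\}$ joined in the diagram write $(A_{ij},A_{ji})$ as a finite sum of terms $s(\omega^+,\omega^-)$ with $s\neq0$. Under the second hypothesis we use stable loops and $s>0$ only. For each term join $i$ to $j$ by a path with new inner vertices that carry the folds $\tau_1,\dots,\tau_p$ of the loop. These paths form a planar graph, to which we apply Proposition~\ref{prop:folds}.

  Consider one path. Give its two outer edges the conductance $g\eta^{-1/2}$ and its inner edges the conductance $\varepsilon\eta^{-1}$, where $g,\varepsilon>0$. At the inner vertices take $\mu=0$ and $\beta=-\eta^{-1}$, except that $\beta=-\eta^{-1}\sign s$ at the first of them. If the variables at the inner vertices are written as $\eta^{1/2}y_1,\dots,\eta^{1/2}y_p$, then
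  \begin{equation*}
    \dot y=\eta^{-1}\bigl(By+gK(\tau_1,0)x_i\mathbf e_1+gK(\tau_p,0)x_j\mathbf e_p\bigr)+O(\eta^{1/2}).
  \end{equation*}
  Here $\mathbf e_1,\mathbf e_p$ are unit vectors, and $B$ is tridiagonal with diagonal $-(\sign s,1,\dots,1)$ and $B_{k,k\pm1}=\varepsilon K(\tau_k,\tau_{k\pm1})$. The path contributes $gK(0,\tau_1)y_1$ to $\dot x_i$ and $gK(0,\tau_p)y_p$ to $\dot x_j$.

  Fix $\varepsilon$ so small that $B$ is hyperbolic, that it is stable if $s>0$, and that $\det(-B)$ has the sign of $s$. We eliminate the variables $y$ of all paths by Lemma~\ref{lem:slow}. By Cramer's rule for the corner entries of $B^{-1}$, the path then contributes
  \begin{equation*}
    \frac{g^2\varepsilon^{p-1}}{\det(-B)}(\omega^+,\omega^-)
  \end{equation*}
  to $(A_{ij},A_{ji})$. We choose $g$ such that the factor equals $s$. The contributions to $A_{ii}$ and $A_{jj}$ are compensated by the choice of $\beta_i$ and $\beta_j$.
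\end{proof}

The next step is a linear version of the usual crossover for planar circuits, see \cite{mccoll}.

\begin{lemma}[Removal of crossings]
  \label{lem:crossings}
  Every vector field \eqref{eq:network} belongs to $\cR_*$.
\end{lemma}
\begin{proof}
  Draw the diagram in the plane by simple arcs with finitely many transversal double crossings. We use induction on the number of crossings, starting with Lemma~\ref{lem:coupling}. Suppose that $j\to i$ crosses $j'\to i'$. Introduce five variables by
  \begin{gather*}
    \eta\dot y_1=x_j-y_1,\qquad \eta\dot y_2=x_{j'}-y_2,\qquad \eta\dot y_3=y_1+y_2-y_3,\\
    \eta\dot y_4=y_3-y_2-y_4,\qquad \eta\dot y_5=y_3-y_1-y_5,
  \end{gather*}
  and replace $A_{ij}x_j$ by $A_{ij}y_4$ and $A_{i'j'}x_{j'}$ by $A_{i'j'}y_5$. Place $y_3$ at the crossing. Place $y_1$, $y_4$ just before and after it on the first arc, and $y_2$, $y_5$ likewise on the second. The arrows $y_2\to y_4$ and $y_1\to y_5$ join neighbouring points on a small circle about $y_3$. Hence the new system has one crossing less and belongs to $\cR_*$. Its fast matrix is triangular with diagonal entries $-1$, and at the fast equilibrium $y_4=x_j$ and $y_5=x_{j'}$. Lemma~\ref{lem:slow} completes the induction.
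\end{proof}

It remains to pass from \eqref{eq:network} to general vector fields. The use of fast variables in quadratic systems for this purpose is known, see for instance \cite{vakulenko00,vakulenko18}.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
  Every polynomial vector field of degree at most two can be written as $X(x)=A(x)+\sum_\nu L_\nu(x)^2b_\nu$, where $A$ is affine, the $L_\nu$ are linear forms and $b_\nu\in\R^n$. By Lemma~\ref{lem:crossings} the system
  \begin{equation*}
    \dot x=A(x)+\eta^{-1/2}\sum_\nu\bigl(y_\nu-L_\nu(x)\bigr)b_\nu,\qquad
    \eta\dot y_\nu=L_\nu(x)-y_\nu+\eta^{1/2}y_\nu^2
  \end{equation*}
  belongs to $\cR_*$. The class $\cR_*$ is invariant under smooth diffeomorphisms, since we can compose the embeddings with them. The substitution $y_\nu=L_\nu(x)+\eta^{1/2}(L_\nu(x)^2+\zeta_\nu)$ yields
  \begin{equation*}
    \dot x=X(x)+\sum_\nu\zeta_\nu b_\nu,\qquad \dot\zeta_\nu=-\eta^{-1}\zeta_\nu+O(\eta^{-1/2}),
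  \end{equation*}
  so $X\in\cR_*$ by Lemma~\ref{lem:slow}.

  Let now $X$ be a polynomial vector field of degree $d\geq3$. Replace one factor $x_ix_j$ in each monomial of degree $d$ by a new variable $y_{ij}$ subject to $\eta\dot y_{ij}=x_ix_j-y_{ij}$. The new system has degree at most $d-1$. By induction and Lemma~\ref{lem:slow} all polynomial vector fields belong to $\cR_*$. They are dense in $C^1_{\mathrm{loc}}(\R^n,\R^n)$, and the theorem follows.
\end{proof}

\section{Applications}
\label{sec:applications}
We return to the Lotka-Volterra non-linearity \eqref{eq:lv} and verify the hypotheses of Theorem~\ref{thm:criterion}.

\subsection{Two competitors}
Assume \eqref{eq:strong}. Then $Z^1:=(a_1/b_{11},0)$ and $Z^2:=(0,a_2/b_{22})$ are sources. So is the positive zero $Z^3=(u^*,v^*)$ of $F$, which is a saddle because $b_{11}b_{22}<b_{12}b_{21}$. Put $G:=D^{-1}F$ and $\alpha_k:=a_k/d_k$. For $W=(u,v)\in(0,\infty)^2$ we have
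\begin{equation*}
  G'(W)=\begin{bmatrix}g_1&-p_1\\-p_2&g_2\end{bmatrix},\qquad p_1=\frac{b_{12}}{d_1}u,\qquad p_2=\frac{b_{21}}{d_2}v,
\end{equation*}
where $g_k-\alpha_k$ is a linear form in $W$. The eigenvalues of this matrix are real and distinct. The larger one, $\kappa(W)$, has a right eigenvector $r=(1,-s)$ and a left eigenvector $\ell=(1,-t)$ with $s,t>0$. The functions $\kappa$, $s$ and $t$ are analytic on $(0,\infty)^2$.

\begin{lemma}[An open set of folds]
  \label{lem:open-folds}
  If $\alpha_1\neq\alpha_2$, then there is a non-empty open set $O\subseteq(0,\infty)^2$ such that every $W\in O$ is the point of a fold with sources $Z^1,Z^2,Z^3$ and total weight $\kappa(W)$.
\end{lemma}
\begin{proof}
  Condition (a) of Definition~\ref{def:fold} can be met with positive weights of sum $\kappa(W)$ if $\kappa(W)>0$ and
  \begin{equation*}
    R(W):=W-G(W)/\kappa(W)
  \end{equation*}
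  lies in the interior of the triangle $Z^1Z^2Z^3$. These requirements define an open set $O_1$, and we show that it is not empty. We have $\kappa(Z^3)>0$ since $\det G'(Z^3)<0$. The sides of the triangle at $Z^3$ have the directions $(b_{12}/b_{11},-1)$ and $(-1,b_{21}/b_{22})$. The matrix with these columns has a positive inverse, so the cone they span contains the positive quadrant. For $W=(1+\varepsilon)Z^3$ we have $G(W)=-\varepsilon(1+\varepsilon)(\alpha_1u^*,\alpha_2v^*)$. Hence for small $\varepsilon>0$ the vector $R(W)-Z^3$ is small and has positive components, which gives $W\in O_1$.

  The matrix $J=D(G'(W)-\kappa(W))$ has the right null vector $r$ and the left null vector $D^{-1}\ell$. Their scalar product is positive. So $0$ is a simple eigenvalue, and the other eigenvalue is real and non-zero. This is (b), and $l$ is a positive multiple of $D^{-1}\ell$.

  The three vectors $Z^\nu-W$ span $\R^2$, which gives the second condition in (c). The first one says that the analytic function $\ell\cdot G''[r,r]$ does not vanish at $W$. By symmetry we may assume that $\alpha_1>\alpha_2$. Then $r$ and $\ell$ tend to $(1,0)$ as $W\to0$, and this function tends to $-2b_{11}/d_1$. It is therefore non-zero on a dense open subset $O$ of $O_1$.
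\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
  For folds at $W_0,W_1,W_2\in O$ the number $K(i,j)$ equals $1+t_is_j$ up to a positive factor depending only on $i$. Both gains of the loop $(1,2)$ are therefore positive, and their difference is a positive multiple of
  \begin{multline*}
    (1+t_0s_1)(1+t_1s_2)(1+t_2s_0)-(1+t_0s_2)(1+t_2s_1)(1+t_1s_0)\\
    =\det\bigl[\,t_i,\;s_i,\;1-s_it_i\,\bigr]_{i=0,1,2}.
  \end{multline*}
  The eigenvector equations read $\kappa=g_1+p_1s=g_2+p_2/s=g_1+p_2t$. They imply that
  \begin{equation*}
    (t,s,1-st)=\frac s{p_2}\,(p_1,p_2,g_1-g_2).
  \end{equation*}
  Now $p_1$ and $p_2$ are non-zero multiples of $u$ and $v$, and $g_1-g_2$ is affine with constant term $\alpha_1-\alpha_2\neq0$. These three functions are thus linearly independent on $O$. Hence we can choose $W_0,W_1,W_2$ such that the determinant is non-zero. The loop is then irreversible, and Theorem~\ref{thm:criterion} applies.
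\end{proof}

\subsection{Three competitors}
The coefficients \eqref{eq:three} belong to the cyclic family of May and Leonard \cite{may-leonard}, in the range where each of the three single-species states is stable. Here one explicit fold and its images under the cyclic symmetry are sufficient.

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
  Assume \eqref{eq:three} first. The unit vectors $Z^1,Z^2,Z^3$ are sources, and $F'(Z^\nu)$ has the eigenvalues $-1,-1,-4$. The point $W=(\frac16,\frac5{12},0)$ satisfies $F(W)+\frac14(Z^1-W)=0$, and
  \begin{equation*}
    J=F'(W)-\tfrac14I=-\frac1{12}\begin{bmatrix}20&10&4\\10&5&25\\0&0&11\end{bmatrix}.
  \end{equation*}
  The eigenvalues of $J$ are $0$, $-25/12$ and $-11/12$. We can take
  \begin{equation*}
    r=(1,-2,0),\qquad l=\tfrac1{55}(11,-22,46).
  \end{equation*}
  Then $\frac12F''[r,r]=(9,0,0)$, so $q=9/5$. Moreover $l\cdot(Z^1-W)=1/3$. Thus $W$ has all the properties of a stable fold, except that its third component is zero. We label it $0$.

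  The shift $(U_1,U_2,U_3)\mapsto(U_3,U_1,U_2)$ commutes with $F$. It produces two more such points, labelled $1$ and $2$, with $r_1=(0,1,-2)$ and $r_2=(-2,0,1)$. We find
  \begin{equation*}
    K(0,1)=K(1,2)=K(2,0)=-\frac{114}{55},\qquad K(0,2)=K(2,1)=K(1,0)=\frac{24}{55}.
  \end{equation*}
  The gains of the loop $(1,2)$ therefore satisfy $\omega^+<0$ and $|\omega^+|>|\omega^-|$.

  By (b) and (c) of Definition~\ref{def:fold}, the equation in (a) together with $\det J=0$ has an invertible derivative with respect to $W$ and the weight of $Z^1$. By the implicit function theorem its solution persists if we add the source $Z^3$ with a small weight $\kappa^3>0$. The third component of $W$ then becomes $\kappa^3/(\kappa-f_3(W))>0$. We treat the two other points in the same way, and obtain three stable folds whose gains still satisfy the above strict inequalities. By the same argument these folds and inequalities persist under small changes of $d_k$, $a_k$ and $b_{kj}$. The claim follows from Theorem~\ref{thm:criterion}.
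\end{proof}

\section{Equal rates: Convergence to equilibria}
\label{sec:convergence}
A linear relation between $p_1$, $p_2$ and $g_1-g_2$ in Section~\ref{sec:applications} means that $\Sigma G$ is a gradient for some constant symmetric matrix $\Sigma\neq0$. So the stationary problem has a variational structure if $a_1/d_1=a_2/d_2$. Under strong competition $\Sigma$ is indefinite, and the associated energy need not decrease along solutions. For equal rates the system is skew-gradient in the sense of \cite{yanagida}. We show that the energy can then be corrected by a term involving time derivatives, a device also known for equations of FitzHugh-Nagumo type, compare \cite{chen-jimbo-morita}.

Assume \eqref{eq:strong}, $a_1=a_2$ and $d_1=d_2$. After scaling time, space and the two densities, the system reads
\begin{equation}
  \label{eq:equal}
  u_t=\Delta u+u(1-\alpha u-v),\qquad v_t=\Delta v+v(1-u-\beta v)
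\end{equation}
with $\alpha=b_{11}/b_{21}$ and $\beta=b_{22}/b_{12}$ in $(0,1)$. We set $S:=\alpha+\beta$ and $h:=1-2\alpha\beta/S\in(0,1)$, and we introduce
\begin{equation*}
  w:=u-v,\qquad \sigma:=\alpha u+\beta v,\qquad L:=2\sigma+h(u+v).
\end{equation*}
Then \eqref{eq:equal} is equivalent to
\begin{equation}
  \label{eq:w-sigma}
  \begin{aligned}
    w_t&=\Delta w+\Phi_1,&\qquad\Phi_1&:=w-\alpha u^2+\beta v^2,\\
    \sigma_t&=\Delta\sigma+\Phi_2,&\Phi_2&:=\sigma-\sigma^2-Sh\,uv,
  \end{aligned}
\end{equation}
where $u=(\sigma+\beta w)/S$ and $v=(\sigma-\alpha w)/S$.

\begin{lemma}[An attracting region]
  \label{lem:region}
  The values of every non-negative, non-zero solution of \eqref{eq:equal} approach the compact set
  \begin{equation*}
    T:=\{(u,v)\in[0,\infty)^2\colon\sigma\leq1,\ L\geq2\}
  \end{equation*}
  as $t\to\infty$, uniformly on $\bar\Omega$. On $T$ we have
  \begin{equation}
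    \label{eq:definite}
    \frac hS(\beta v-\alpha u)^2<L-\frac32.
  \end{equation}
\end{lemma}
\begin{proof}
  From $\sigma_t\leq\Delta\sigma+\sigma-\sigma^2$ we get $\limsup_{t\to\infty}\max_{\bar\Omega}\sigma\leq1$. Write $L=k_1u+k_2v$ with $k_1=2\alpha+h$ and $k_2=2\beta+h$. Then $k_1k_2=2S+h^2$ and $k_1+k_2=2S+2h$. It follows that
  \begin{equation*}
    L_t-\Delta L-L+\tfrac12L^2=\tfrac h2\bigl(k_1u^2-2(2-h)uv+k_2v^2\bigr).
  \end{equation*}
  The right hand side is non-negative because $k_1k_2-(2-h)^2=2(\alpha-\beta)^2/S$. By the strong maximum principle $L$ is strictly positive for $t>0$. Comparison with the logistic equation gives $\liminf_{t\to\infty}\min_{\bar\Omega}L\geq2$.

  On $T$ we have $|\beta v-\alpha u|\leq\sigma$ and $0<\sigma<S(u+v)$. So the left hand side of \eqref{eq:definite} is less than $\sigma h(u+v)=\sigma(L-2\sigma)$. It remains to note that
  \begin{equation*}
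    L-\tfrac32-\sigma(L-2\sigma)=(1-\sigma)(L-2)+2\bigl(\sigma-\tfrac12\bigr)^2\geq0.\qedhere
  \end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
  Consider a non-negative, non-zero solution and write $U:=(w,\sigma)$. It is bounded, it is smooth for $t>0$, and its orbit for $t\geq1$ is relatively compact in $C^2(\bar\Omega,\R^2)$. As functions of $w$ and $\sigma$ the non-linearities in \eqref{eq:w-sigma} satisfy
  \begin{equation*}
    \partial_\sigma\Phi_1=\frac2S(\beta v-\alpha u),\qquad
    \partial_w\Phi_2=-h(\beta v-\alpha u),\qquad
    \partial_\sigma\Phi_2=1-L.
  \end{equation*}
  Hence there is a polynomial $H$ with $\partial_wH=Sh\,\Phi_1$ and $\partial_\sigma H=-2\Phi_2$. Define
  \begin{equation*}
    \mathcal E(U):=\int_\Omega\Bigl(\frac{Sh}2|\nabla w|^2-|\nabla\sigma|^2-H(w,\sigma)\Bigr)dx,\qquad
    \mathcal V(t):=\mathcal E(U(t))+2\|\sigma_t(t)\|_2^2.
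  \end{equation*}
  Then $\frac d{dt}\mathcal E(U)=-Sh\|w_t\|_2^2+2\|\sigma_t\|_2^2$. We differentiate the equation for $\sigma$ with respect to $t$ and test it with $4\sigma_t$. Adding the two identities yields
  \begin{equation*}
    -\dot{\mathcal V}=4\|\nabla\sigma_t\|_2^2+\int_\Omega\Bigl(Sh\,w_t^2+4h(\beta v-\alpha u)w_t\sigma_t+(4L-6)\sigma_t^2\Bigr)dx.
  \end{equation*}
  By \eqref{eq:definite} the quadratic form under the integral is uniformly positive definite for $(u,v)$ near $T$. Lemma~\ref{lem:region} thus provides $c>0$ such that
  \begin{equation}
    \label{eq:lyapunov}
    \dot{\mathcal V}\leq-c\|U_t\|_2^2
  \end{equation}
  for all large $t$. As $\mathcal V$ is bounded, $\int_1^\infty\|U_t\|_2^2\,dt<\infty$. Consequently every accumulation point of the orbit is an equilibrium. Let $\varphi$ be one of them. Then $\mathcal V(t)$ eventually decreases to $\mathcal E(\varphi)$. If it reaches that value, then $U$ is stationary from then on, so assume that it does not.

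  We apply Lemma~\ref{lem:ls} with $\Sigma=\diag(Sh,-2)$, noting that $\mathcal E'(U)=-\Sigma U_t$. On the closure of the orbit the topologies of $L^2$ and $C^2$ coincide. Hence there are $\varepsilon>0$ and $\theta\in(0,\frac12]$ such that
  \begin{equation*}
    \bigl(\mathcal V-\mathcal E(\varphi)\bigr)^{1-\theta}\leq|\mathcal E(U)-\mathcal E(\varphi)|^{1-\theta}+C\|U_t\|_2^{2(1-\theta)}\leq C\|U_t\|_2
  \end{equation*}
  whenever $t$ is large and $\|U(t)-\varphi\|_2<\varepsilon$. At such times \eqref{eq:lyapunov} implies that
  \begin{equation*}
    \|U_t\|_2\leq-C\frac d{dt}\bigl(\mathcal V-\mathcal E(\varphi)\bigr)^\theta.
  \end{equation*}
  Choose a large $t_0$ with $\|U(t_0)-\varphi\|_2+C(\mathcal V(t_0)-\mathcal E(\varphi))^\theta<\varepsilon$. Integration shows that $\|U(t)-\varphi\|_2<\varepsilon$ for all $t\geq t_0$ and that $\int_{t_0}^\infty\|U_t\|_2\,dt<\infty$. Hence $U(t)\to\varphi$ in $L^2$, and by compactness also uniformly.
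\end{proof}

\appendix
\section{Appendix: Some facts on centre manifolds and gradient inequalities}
We record two standard tools in the form in which they are used above. In the first one it is important that $\delta$ does not depend on the space $Y$.

\begin{lemma}[Centre manifold]
  \label{lem:centre}
  Let $O'\Subset O\subseteq\R^n$ and $C_0,\rho,\varepsilon>0$. There exists $\delta>0$ with the following property. Let $B$ generate a holomorphic $C_0$-semigroup on a Banach space $Y$, with complementary spectral projections $P_s,P_u$ such that $\|e^{tB}P_s\|+\|e^{-tB}P_u\|\leq C_0e^{-t/C_0}$ for $t\geq0$. Let $f$ and $g$ be $C^1$-maps of $C^1$-norm at most $\delta$ from $O\times\{\|y\|<\rho\}$ to $\R^n$ and $Y$. Then there is $\Theta\in C^1(O',Y)$ of $C^1$-norm less than $\varepsilon$ such that $(x,\Theta(x))$ solves
  \begin{equation}
    \label{eq:centre}
    \dot x=f(x,y),\qquad\dot y=By+g(x,y)
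  \end{equation}
  whenever $x$ solves $\dot x=f(x,\Theta(x))$ in $O'$. If $P_u=0$ and $\Lambda\subseteq O'$ is an asymptotically stable compact invariant set of the latter equation, then the graph of $\Theta$ over $\Lambda$ is asymptotically stable for \eqref{eq:centre}.
\end{lemma}
\begin{proof}
  Multiply $f$ and $g$ by a function in $C_c^\infty(O)$ that equals one on $O'$, and compose them in $y$ with the radial retraction onto $\{\|y\|\leq\rho/2\}$. The new maps are defined on $\R^n\times Y$, their bounds and Lipschitz constants are $O(\delta)$, and they are $C^1$ where $\|y\|<\rho/2$. For small $\delta$ the global centre manifold theorem applies, see \cite{vanderbauwhede-iooss} and \cite[Sections~6.1 and~9.1]{henry}. It states that the entire solutions with bounded $y$ fill the graph of a map $\Theta\colon\R^n\to Y$ whose bound and Lipschitz constant are $O(\delta)$. This map is $C^1$ because its graph lies in the strip where the non-linearity is $C^1$. The constants depend on $B$ only through $C_0$.

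  If $P_u=0$, then moreover every solution of the modified system stays within $C\|y(0)-\Theta(x(0))\|e^{-t/(2C_0)}$ of some solution on the graph. If the former starts close to the graph over $\Lambda$, then so does the latter. Both then remain close to that set, where the system is unmodified, and approach it.
\end{proof}

The second tool is Simon's inequality \cite{simon}. We recall the argument to make clear that the leading part need not be definite.

\begin{lemma}[\L ojasiewicz-Simon inequality]
  \label{lem:ls}
  Let $\Sigma$ be an invertible diagonal matrix and $H$ a polynomial on $\R^m$. For $p>N$ let $\mathcal X:=\{U\in W^{2,p}(\Omega,\R^m)\colon\partial_\nu U=0\}$, and put
  \begin{equation*}
    \mathcal E(U):=\int_\Omega\bigl(\tfrac12\nabla U\cdot\Sigma\nabla U-H(U)\bigr)\,dx,\qquad
    \mathcal E'(U):=-\Sigma\Delta U-\nabla H(U).
  \end{equation*}
  If $\varphi\in\mathcal X$ and $\mathcal E'(\varphi)=0$, then there are $\theta\in(0,\frac12]$ and $C>0$ such that $|\mathcal E(U)-\mathcal E(\varphi)|^{1-\theta}\leq C\|\mathcal E'(U)\|_2$ for all $U$ near $\varphi$ in $\mathcal X$.
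\end{lemma}
\begin{proof}
  The operator $\mathcal L:=-\Sigma\Delta-H''(\varphi)$ is self-adjoint in $L^2$ and has compact resolvent. Let $\Pi$ be the orthogonal projection onto its kernel. Then $\mathcal L+\Pi$ is invertible in $L^2$ and in $L^p$. By the analytic inverse function theorem the equation $\mathcal E'(\psi)+\Pi(\psi-\varphi)=z$ has a solution $\psi(z)\in\mathcal X$ near $\varphi$ that depends analytically on small $z\in\ker\mathcal L$.

  Given $U$ near $\varphi$ put $z:=\Pi(U-\varphi)$. Then $(\mathcal L+\Pi+V)(U-\psi(z))=\mathcal E'(U)$, where $V$ is a matrix function with small supremum norm. Hence $\|U-\psi(z)\|_{H^2}\leq C\|\mathcal E'(U)\|_2$. It follows that
  \begin{equation*}
    |\mathcal E(U)-\mathcal E(\psi(z))|\leq C\|\mathcal E'(U)\|_2^2
    \qquad\text{and}\qquad
    |\nabla(\mathcal E\circ\psi)(z)|\leq C\|\mathcal E'(U)\|_2.
  \end{equation*}
  The assertion now follows from \L ojasiewicz's gradient inequality for the analytic function $\mathcal E\circ\psi$ of finitely many variables.
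\end{proof}

\end{document}
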